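\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Extremal disc counts]{Extremal disc counts of monotone Lagrangian tori and congruences from multiple covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the extremal counts of Maslov $2$ discs for every monotone Lagrangian torus in every closed or tame symplectic manifold, in any dimension. At the outer vertices of the Newton polytope of the disc potential the count is exactly $\pm1$, and the outer edge polynomials are products of cyclotomic polynomials. Both facts follow from supercongruences for the powers of the potential, which we prove by studying the rotation action on discs of high Maslov index. A further consequence is a supercongruence for quantum periods.
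\end{abstract}

\maketitle

\section{Introduction and main results}\label{S:intro}

In this paper $(M,\omega)$ is a symplectic manifold of dimension $2n$, closed or more generally tame, and $L\subset M$ is a monotone Lagrangian torus with a fixed orientation and spin structure. Section~\ref{S:basic} contains the standard notions and analytic results that we use. We identify $L$ with $\R^n/\Z^n$, and rescale $\omega$ so that the area of a disc is half its Maslov index. For $B\in\pi_2(M,L)$ of Maslov index $2$, let $n_B$ be the signed number of pseudo-holomorphic discs of class $B$ through the base point. Put
$$W=\sum_B n_B\,x^{\partial B},\qquad \Delta=\operatorname{conv}\big(\{0\}\cup\{\partial B: n_B\neq0\}\big)\subset\R^n .$$
The Laurent polynomial $W$ is the disc potential of $L$. We call a face of $\Delta$ \emph{outer} if it does not contain $0$.

Buhovsky~\cite{Bu} proved Audin's conjecture for monotone tori in $\R^{2n}$, and his argument shows that some $n_B$ is odd. The potential has since become the main tool for telling monotone tori apart, and one would like to know which Laurent polynomials can occur. The following theorem needs no further hypothesis on $M$, $L$ or $n$.

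\begin{thm}\label{T:vertex}
\begin{enumerate}
\item Let $\beta\neq0$ be a vertex of $\Delta$. Exactly one class $B$ with $\partial B=\beta$ has $n_B\neq0$. For this class $n_B=\pm1$, and $\beta$ is primitive in $H_1(L;\Z)$.
\item The part of $W$ on an outer edge with endpoint $\beta$ and primitive direction $v$ is $\pm x^\beta f(x^v)$, where $f$ is a product of cyclotomic polynomials.
\end{enumerate}
\end{thm}

Thus $\Delta$ is the convex hull of $0$ and the Newton polytope of $W$, and this remains true if $W$ is reduced modulo any prime. In $\R^{2n}$ every face of the Newton polytope is outer, so every monotone torus there has a class whose disc count is exactly $\pm1$. If $0$ is interior to $\Delta$, as is expected when $M$ is Fano, then $\Delta$ is a Fano polytope and $W$ is normalised up to signs. These are the two conditions imposed on mirror Laurent polynomials at the outset in~\cite{CKPT}.

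Theorem~\ref{T:vertex} comes from an arithmetic property of $W$. Write $c_k(\gamma)$ for the coefficient of $x^\gamma$ in $W^k$, and $v_p$ for the $p$-adic valuation.

\begin{thm}\label{T:cong}
Let $p$ be an odd prime and $e=p^r$ with $r\ge1$. Let $k$ be a positive multiple of $e$, and let $0\ne\gamma\in e\Z^n$. Assume that either
\begin{enumerate}
\item[(a)] $\gamma/k$ lies on an outer face of $\Delta$, or
\item[(b)] $e\notin c_1(\pi_2(M))$.
\end{enumerate}
Then
$$c_k(\gamma)\equiv c_{k/p}(\gamma/p)\pmod{p^{\,v_p(k)+r}}.$$
\end{thm}

Every integer Laurent polynomial satisfies this congruence modulo $p^{v_p(k)}$. The extra factor $p^r$ is the symplectic content. For the Clifford torus in $\R^4$ and $r=1$ one recovers Babbage's congruence $\binom{pa}{pb}\equiv\binom ab \pmod{p^2}$.

\begin{thm}\label{T:period}
Let $a_k$ be the constant term of $W^k$. If $p$ is an odd prime and $p^r\notin c_1(\pi_2(M))$, where $r\geq1$, then $a_{jp^r}\equiv a_{jp^{r-1}}\pmod{p^{2r}}$ for all $j\ge1$.
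\end{thm}

If $M$ is closed and $L$ is monotone on $H_2(M,L)$, then $a_k$ is the descendant Gromov--Witten invariant $k!\,\langle\psi^{k-2}\mathrm{pt}\rangle_k$ for $k\geq 2$, by Tonkonog~\cite{To}. The hypothesis on Chern numbers cannot be dropped: for $\C P^2$ we have $a_3=6$ and $a_1=0$.

Potentials have been computed for many particular tori, by Cho and Oh, Auroux, Vianna, Pascaleff and Tonkonog, and Venugopalan and Woodward~\cite{CO,Au,Vi,PT,VW}. For arbitrary tori, the existence of Maslov $2$ discs was extended beyond the monotone case by Cieliebak and Mohnke~\cite{CM}, and the numbers $a_k$ were determined in~\cite{To}. The closest result to Theorem~\ref{T:vertex} is due to Adaloglou and Hauber~\cite[Theorem 3.3]{AH}. In their classification of monotone tori in $\C P^2$ they show that the vertex coefficients equal $1$, using the periods of $\C P^2$ and positivity in dimension four. We use neither. On the other hand, we do not treat $p=2$, and we do not determine the signs in Theorem~\ref{T:vertex}.

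The idea is the following. Suppose that $c$ discs of one class pass through each point of $L$. We consider discs of Maslov index $2p$ whose area measure has vanishing moments of orders $1,\dots,p-1$. Modulo rotation they form a surface. Its ends are ``necklaces'' of $p$ discs of Maslov index $2$, and $(c^p-c)/p$ of these have no symmetry. Each of them contributes $1$ to a $\Z/p$-valued invariant that vanishes on boundaries. Hence $c^p\equiv c\pmod{p^2}$, provided that multiple covers and sphere bubbles contribute nothing. Most of the work is to prove this proviso for all powers of $p$.

Obtaining $W^k$ by degenerating a constrained curve is an idea from~\cite{CM,To}. The branching of simple curves from multiple covers was studied by Taubes~\cite{Ta} and later in~\cite{IP,BS}. Our invariant is modelled on the summand $H_1(BG)$ in tom Dieck's splitting of the first equivariant stable stem~\cite{tD}. The congruences are of the kind that defines the $2$-functions of Schwarz, Vologodsky and Walcher~\cite{SVW}, and the step from such congruences to roots of unity is a special case of a theorem of M\"uller~\cite{Mu}.

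In Section~\ref{S:main} we deduce Theorems~\ref{T:vertex}--\ref{T:period} from two technical results, Theorems~\ref{T:zero} and~\ref{T:value}. Section~\ref{S:constr} constructs the invariant and the moduli spaces, and ends with the statements of these two results. They are proved in Section~\ref{S:proofs}.

\section{Proof of main results}\label{S:main}

For $p,e,k,\gamma$ as in Theorem~\ref{T:cong}, Section~\ref{S:constr} produces an element $I\in\Z/e$ with the following properties.
\begin{itemize}
\item $I=0$ (Theorem~\ref{T:zero}).
\item The number $\big(c_k(\gamma)-c_{k/p}(\gamma/p)\big)/k$ is $p$-integral, and is congruent to $\pm I$ modulo $e$ (Theorem~\ref{T:value}).
\item At a vertex $\beta\ne0$ both statements hold class by class. More precisely, let $\Gamma\subset\pi_2(M,L)$ be generated by the classes $B$ with $\partial B=\beta$ and $n_B\ne0$. These differ by central elements, so $\Gamma$ is a finitely generated abelian group. Put $F=\sum_{\partial B=\beta}n_B[B]\in\Z[\Gamma]$ and $\Psi[A]=[A^p]$. Then the two theorems give
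\begin{equation}\label{E:refined}
F^{p^r}\equiv\Psi\big(F^{p^{r-1}}\big)\pmod{p^{2r}}
\end{equation}
for every odd prime $p$ and every $r\geq1$.
\end{itemize}
Theorem~\ref{T:cong} follows at once from the first two properties.

\begin{proof}[Proof of Theorem~\ref{T:vertex}]
(1) Let $\chi$ be a character of $\Gamma$ of finite order $N$, and suppose that $z=\chi(F)\ne0$. Choose an odd prime $p\equiv1\pmod N$ not dividing the norm of $z$, and embed $\Z[e^{2\pi i/N}]$ in the $p$-adic integers $\Z_p$. Since $\chi\circ\Psi=\chi$, the congruence~\eqref{E:refined} gives $(z^{p-1})^{p^{r-1}}\equiv1\pmod{p^{2r}}$. Hence $z^{p-1}\equiv1\pmod{p^{r+1}}$ for all $r$, and $z$ is a root of unity.

So $|\chi(F)|\le1$ for all characters of finite order. Choose a finite quotient of $\Gamma$ into which the support of $F$ injects. Parseval's identity on this quotient gives $\sum_{\partial B=\beta}n_B^2\le1$. As $F\ne0$, the first two assertions follow.

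Let $\M_\beta$ be the space of Maslov $2$ discs with boundary class $\beta$ and one boundary marked point. It is a circle bundle over the space of unmarked discs, and $\ev\colon\M_\beta\to L$ sends a fibre to the class $\beta$. Take a basis $\theta_1,\dots,\theta_n$ of $H^1(L;\Z)$ with $\theta_i(\beta)=0$ for $i>1$. The classes $\ev^*\theta_i$ with $i>1$ come from the base, so $\deg\ev$ is a multiple of $\theta_1(\beta)$ (compare~\cite[Lemma 2.2]{AH}). This degree is $\pm1$, so $\beta$ is primitive.

(2) By (1) we may write $f(t)=\prod_i(1-\lambda_it)$ with algebraic units $\lambda_i$. Put $\pi_j=\sum_i\lambda_i^j$. Choose an odd prime $p$ such that all $\lambda_i$ lie in $\Z_p$ and distinct ones are distinct modulo $p$. Fix $j=j_0p^r$ with $j_0,r\ge1$. Apply Theorem~\ref{T:cong}(a) with $k=p^R$ and $\gamma=k\beta+jv$, where $R$ is large. This gives
$$k^{-1}\big([t^j]f^k-[t^{j/p}]f^{k/p}\big)\in p^r\Z_p ,$$
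where $[t^j]$ denotes a coefficient. Since $f^k=\exp(k\log f)$, the left side tends $p$-adically to $(\pi_{j/p}-\pi_j)/j$ as $R\to\infty$. Hence $\pi_{j_0p^r}\equiv\pi_{j_0p^{r-1}}\pmod{p^{2r}}$.

Write $\lambda_i=\zeta_i\exp(t_i)$ with $\zeta_i^{p-1}=1$ and $t_i\in p\Z_p$. The congruence becomes
$$j_0p^{r-1}(p-1)\sum_i\zeta_i^{j_0}t_i\equiv0\pmod{p^{2r}} .$$
Letting $r\to\infty$ we get $\sum_i\zeta_i^{j_0}t_i=0$ for all $j_0$. Distinct $\lambda_i$ have distinct $\zeta_i$, so all $t_i$ vanish by Vandermonde. Thus every $\lambda_i$ is a root of unity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:period}]
The product of $L$ with a circle of area $1$ is a monotone torus in $M\times\C$. Its potential is $W+x_{n+1}$, up to signs that do not affect the congruences. Let $b>j$ be a power of $p$. Theorem~\ref{T:cong}(b), with $k=(j+b)p^r$ and $\gamma=(0,bp^r)$, gives
$$\binom{(j+b)p^r}{bp^r}a_{jp^r}\equiv\binom{(j+b)p^{r-1}}{bp^{r-1}}a_{jp^{r-1}}\pmod{p^{2r}} .$$
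The two binomial coefficients are prime to $p$ by Lucas' theorem. They agree modulo $p^{2r}$, by Theorem~\ref{T:cong} for the Clifford torus in $\R^4$.
\end{proof}

\section{Circle actions, moment conditions, and the invariant}\label{S:constr}

Fix $p,e,k,\gamma$ as in Theorem~\ref{T:cong}. Let $S^1=\R/\Z$, let $H_m\subset S^1$ be the subgroup of order $m$, and put $G=H_k$.

\subsection{An invariant of circle actions}

A \emph{model of dimension} $q\in\{1,2\}$ consists of the following data.
\begin{itemize}
\item A smooth $S^1$-manifold $T$, with boundary allowed if $q=2$, and an equivariant vector bundle $E\to T$, with an orientation of $\det TT\otimes\det E$. At every $y\in T$ we require $T_yT\cong E_y\oplus\R^{q+1}$ as representations of the isotropy group.
\item A continuous equivariant section $s$ of $E$ with compact zero set.
\item A continuous map $\varphi\colon T\to\R/\Z$ with $\varphi(t\cdot y)=\varphi(y)+et$. In particular every isotropy group is $H_m$ for some $m\mid e$.
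\item A framing, defined as follows. Let $1<m\mid e$ and $0<a<m/2$. Over the fixed set $T^{H_m}$, let $N_{m,a}\subset TT$ and $E_{m,a}\subset E$ be the summands on which $1/m$ acts as a rotation by $2\pi a/m$. Give them the complex structures for which this rotation is $\exp(2\pi ia/m)$. They have equal rank. Put $\Lambda_{m,a}=\Hom(\det N_{m,a},\det E_{m,a})$. A \emph{framing} is an invariant nowhere zero section $\tau_{m,a}$ of $\Lambda_{m,a}^{\otimes2}$ for each $m$ and each $a$ prime to $p$.
\end{itemize}
If $s$ is smooth, its derivative at a zero in $T^{H_m}$ restricts to a complex linear map $N_{m,a}\to E_{m,a}$. Call its determinant $\delta_{m,a}$. For $a$ prime to $p$ we get an invariant complex function $\Theta_{m,a}=\delta_{m,a}^2/\tau_{m,a}$ on these zeros.

Let $X$ be a model of dimension $1$ whose section is transverse to zero. Then $s^{-1}(0)/S^1$ is a union of oriented circles $C$, each with constant isotropy. If the isotropy is trivial, lift $C$ to a loop in $T$, and let $h(C)\in\Z/e$ be the degree of $\varphi$ on this loop. It does not depend on the lift. If the isotropy is $H_m$ with $m>1$, put
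$$h(C)=\frac em\sum_{0<a<m/2,\ p\nmid a}(2a)^{-1}\operatorname{wind}_C(\Theta_{m,a})\in\Z/e ,$$
with inverses taken modulo $m$. Define $I(X)=\sum_Ch(C)$.

\begin{lem}\label{L:model}
The section of a one-dimensional model $X$ can be made transverse by a small equivariant perturbation, and $I(X)$ does not depend on the perturbation. If $X$ is the boundary of a two-dimensional model, then $I(X)=0$.
\end{lem}

In particular $I$ is invariant under homotopies with compact zero set. If $s=(s',s'')$ with $s''$ smooth and transverse to zero, we may restrict $s'$ to the zero set of $s''$. We call this a \emph{reduction}. It changes neither the zero set nor the lines $\Lambda_{m,a}$, and so it preserves $I$.

We also use \emph{$G$-models}. These are the same data with $G$ in place of $S^1$ and with $T_yT\cong E_y\oplus\R^q$. Their invariant is that of the induced model on $S^1\times_GT$. Winding numbers can be computed on finite covers, so this invariant depends only on the non-equivariant homotopy class of the framing.

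\subsection{Discs with vanishing moments}

Fix a generic compatible $J$. Let $\ev\colon\M\to L$ be the evaluation map on Maslov $2$ discs with one boundary marked point, and let $S\subset M$ be the union of the $J$-spheres of area $1$. By Sard's theorem we can choose the origin of $L$ so that
\begin{equation}\label{E:origin}
\parbox{0.8\textwidth}{for every $x\in\Q^n$, the circle $x+\R\gamma$ in $L$ misses $S$ and is transverse to $\ev$.}
\end{equation}
Put $\gamma_0=\gamma/e$, and fix a splitting $\R^n=\R^{n-1}\oplus\R\gamma_0$.

Let $D$ be the closed unit disc. Let $V$ be a finite-dimensional rotation-invariant space of inhomogeneous terms on $D\times M$, with compact support in $(\operatorname{int}D\setminus0)\times M$. We will enlarge $V$ finitely many times. An \emph{ideal disc} is a tuple $(u,\nu,\ell,\dd)$ as follows.
\begin{itemize}
\item $\nu\in V$, and $u\colon(D,\partial D)\to(M,L)$ solves $\bar\partial_Ju=\nu(z,u)$.
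\item $\ell\colon\R\to\R^n$ lifts the loop $u|_{\partial D}$ and satisfies $\ell(t+1)=\ell(t)+\gamma$. We take $\ell$ modulo translation by $\Z\gamma_0$.
\item $\dd$ is an effective divisor in $\operatorname{int}D$ with $\int u^*\omega+\deg\dd=k$, and $u$ maps the points of multiplicity one of $\dd$ into $S$.
\end{itemize}
The divisor is meant to record the positions and areas of sphere bubbles. Put $\sigma=u^*\omega+\dd$, a signed measure of mass $k$. A sequence of ideal discs converges if $\nu$ and $\ell$ converge, $u$ converges smoothly away from finitely many interior points, and $\sigma$ converges weakly. By Gromov compactness the ideal discs form a locally compact metrizable space $\U$. Rotation of $D$ gives an $S^1$-action on $\U$. Put
$$P_j=\int_Dz^j\,d\sigma,\qquad\int_0^1\ell(t)\,dt=(y,\varphi)\in\R^{n-1}\times\R/\Z ,$$
$$s=(\nu,y,P_1,\dots,P_{k-1})\colon\ \U\to E=V\oplus\R^{n-1}\oplus\C^{k-1}.$$
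The map $s$ is continuous and equivariant, and rotation by $t$ adds $et$ to $\varphi$.

A \emph{necklace} is a constant disc with $k$ Maslov $2$ discs attached at the vertices of a regular $k$-gon inscribed in $\partial D$.

\begin{lem}\label{L:ends}
At every zero of $s$ we have $|P_k|<k$. A sequence of zeros that leaves every compact subset of $\U$ has a subsequence with $\dd=0$ which Gromov converges to a necklace. In particular $|P_k|\to k$.
\end{lem}

Call an ideal disc \emph{bad} if at least one of the following holds:
\begin{itemize}
\item $\deg\dd\ge k$;
\item $\dd$ has a point of multiplicity at least $3$, or a double point which is mapped into $S$;
\item $\dd$ contains $0$, and the ideal disc has non-trivial isotropy.
\end{itemize}
The bad discs form a closed invariant set. The next lemma is the only place where hypothesis (a) or (b) is used.

\begin{lem}\label{L:clean}
After enlarging $V$ and changing $s$ equivariantly on a compact subset of $\U$, no zero of $s$ is bad.
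\end{lem}

Make this change. Pull $s$ back to the space of stable maps of area $k$ that consist of a principal component $(u,\nu,\ell)$ and sphere bubbles at interior points. This space maps properly to $\U$. At a zero of $s$, each bubble tree has area $1$, or has area $2$ and is attached at a point outside $S$. So it is a single simple sphere.

By Lemma~\ref{L:ends}, the zeros and the limiting necklaces form a compact set. We enlarge $V$ so that all of them are regular. By (G1) of Section~\ref{S:basic}, the zeros then have an invariant neighbourhood $T$ which is a smooth oriented $S^1$-manifold.

Choose an invariant function $\psi\colon\U\to[0,1]$ that vanishes where $s$ was changed and equals $1$ outside a compact set. Put $\rho=\psi|P_k|/k$. For small $\varepsilon>0$, let $X_\varepsilon$ be the manifold $T$ with the section
$$(s,\ \rho-1+\varepsilon)\colon T\to E\oplus\R .$$
By Lemma~\ref{L:ends}, its zeros are the zeros of the original $s$ with $|P_k|=k(1-\varepsilon)$. Near them $s$ is unchanged and $\psi=1$.

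\subsection{The framing}\label{S:framing}

Let $m\mid e$ and $d=k/m$. A point of $T^{H_m}$ without bubbles has the form $u(z)=v(z^m)$, where $v$ has Maslov index $2d$. Let $D_u$ be the linearization of $\bar\partial_J-\nu$ at $u$. Deform the operator on $v^*TM$ to the standard one with partial Maslov indices $(2d,0,\dots,0)$, and pull back. This shows that the index of $D_u$ is the $H_m$-representation $\R^n\oplus\C_1\oplus\dots\oplus\C_k$, where $\C_j$ has weight $j$. Hence $T_uT\cong E\oplus\R^3$. The same holds at fixed points with bubbles. Indeed, for $m>1$ the bubbles lie away from $0$, so they can be glued symmetrically.

Let $m>1$. Use the coordinate $z=\exp2\pi(\varsigma+it)$ on $D\setminus0$. For $0<\alpha<1$, let $D_\alpha$ be the complexification of $D_u$, acting from $W^{1,2}$ to $L^2$ on sections of $u^*TM\otimes_\R\C$ that have boundary values in $TL\otimes\C$ and satisfy
$$\xi(\varsigma,t+1/m)=\exp(2\pi i\alpha)\,\xi(\varsigma,t).$$
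The asymptotic operator has spectrum $\pm2\pi m(\alpha+\Z)$, which does not contain $0$. So the $D_\alpha$ form a continuous family of Fredholm operators. By removal of singularities, the kernel and cokernel of $D_{a/m}$ are the corresponding isotypic parts of those of $D_u\otimes\C$. In particular $D_\alpha$ has complex index $2d$.

Let $E_\alpha$ be the sum of the characters of $\R$ of weights $m(\alpha+j)$, for $-d\le j<d$. For $\alpha=a/m$ this is the isotypic part of the complexified space of moments $\C^{k-1}$. Put $\Lambda_\alpha=\Hom(\det D_\alpha,\det E_\alpha)$. The exact sequence
$$0\to\ker D_{a/m}\to N_{m,a}\to V_{m,a}\to\operatorname{coker}D_{a/m}\to0$$
identifies $\Lambda_{a/m}$ with $\Lambda_{m,a}$.

Rotation by $1/m$ acts trivially on $\Lambda_\alpha$, because $\dim E_\alpha$ equals the index of $D_\alpha$. So the $\Lambda_\alpha$ form a continuous family of $S^1$-equivariant line bundles. At $\alpha=1/2$, complex conjugation gives $\Lambda_{1/2}$ an invariant real structure. The square of a real unit vector is then an invariant trivialization of $\Lambda_{1/2}^{\otimes2}$. We transport it equivariantly in $\alpha$ to $a/m$, and call the result $\tau_{m,a}$.

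\begin{thm}\label{T:zero}
After an invariant homotopy, $\tau$ extends over the points with bubbles, so $X_\varepsilon$ is a one-dimensional model. Its invariant vanishes, and so does the invariant of any union of its components.
\end{thm}

Suppose that $\beta\ne0$ is a vertex, $k=e$ and $\gamma_0=\beta$. The segment from $0$ to $\ell(0)$ assigns a class $A\in\pi_2(M,L)$ to each point of $T$. This is well defined. Replacing $\ell$ by $\ell+\beta$ conjugates $A$ by a class $B$ with $\partial B=\beta$, and $A$ is $B^k$ times a central element. In this case let $X_\varepsilon^A$ be the part of $X_\varepsilon$ of class $A$.

\begin{thm}\label{T:value}
The number $\big(c_k(\gamma)-c_{k/p}(\gamma/p)\big)/k$ is $p$-integral, and is congruent to $\pm I(X_\varepsilon)$ modulo $e$. In the vertex case, $\pm I(X_\varepsilon^A)$ is congruent to the coefficient of $[A]$ in $\big(F^k-\Psi(F^{k/p})\big)/k$.
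\end{thm}

\section{Vanishing and computation of the invariant -- proofs}\label{S:proofs}

\begin{proof}[Proof of Lemma~\ref{L:model}]
We treat $q=1$ and $q=2$ together, and may assume that $s$ and $\varphi$ are smooth. Let $Z_m$ be the set of zeros with isotropy exactly $H_m$, modulo $S^1$. By descending induction on $m$ we perturb $s$ so that:
\begin{enumerate}
\item[(i)] $Z_m$ is cut out transversally in $T^{H_m}$. It is then a $q$-manifold, which we orient using the complex orientations of all the $N_{m,a}$ and $E_{m,a}$.
\item[(ii)] On $Z_m$, the $\delta_{m,a}$ with $0<a<m/2$ have finitely many zeros, all non-degenerate, and no two of them vanish together. For $q=1$, and on the boundary for $q=2$, they have no zeros.
\end{enumerate}
Away from the zeros with larger isotropy this is ordinary transversality on the quotient by a free action. For (ii), note that adding sections linear in the normal directions changes the normal derivative arbitrarily. So we only have to check that (i) and (ii) already hold near a point of $Z_{m'}$ with $m'>m$.

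If no $\delta_{m',a}$ vanishes at that point, then $s$ is transverse there, and all nearby zeros lie in $Z_{m'}$. Suppose that $\delta_{m',a}$ vanishes. Restrict to a level set of $\varphi$, and eliminate the transverse directions by the implicit function theorem. We are left with an $H_{m'}$-equivariant equation $f(x,\xi)=0$. Here $\xi$ and $f$ lie in $\C_a$, the variable $x\in\C$ is a coordinate on $Z_{m'}$, and
$$f(x,0)=0,\qquad\partial_\xi f(x,0)=x .$$
The function $f/\xi$ is smooth in $x$ and the polar coordinates of $\xi$, and equals $x$ at $|\xi|=0$. So the zeros with $\xi\ne0$ form a transversally cut out punctured disc, parametrized by $\xi$. Its orientation is the complex one times the sign of the zero of $\delta_{m',a}$. Its isotropy group is $H_m$ with $m=\gcd(a,m')$. This group fixes the degenerate direction, so the $\delta_{m,a'}$ are non-zero at and near the puncture.

This completes the induction. For $q=1$ it shows that $s$ is transverse. For $q=2$ it shows that each $Z_m$ is a compact surface with finitely many punctures. If $s$ is already transverse on the boundary, we need not change it there.

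Let $q=2$. For $m>1$ and $p\nmid a$, let $z_{m,a}$ be the signed number of zeros of $\delta_{m,a}$ on $Z_m$. The function $\Theta_{m,a}$ extends without zeros over the punctures, so its winding number along $\partial Z_m$ is $2z_{m,a}$. Hence the boundary circles with non-trivial isotropy contribute
\begin{equation}\label{E:fixed}
\sum_{m,a}\frac em\,a^{-1}z_{m,a}.
\end{equation}
These same zeros are exactly the punctures of $Z_1$. A small loop around such a puncture lifts to the arc $0\le\arg\xi\le2\pi/m$ in a level set of $\varphi$. The end of the arc is obtained from its beginning by the action of $a^{-1}/m\in H_m$. Closing the arc along the orbit gives a lift on which $\varphi$ has degree $-(e/m)a^{-1}$.

A circle bundle over a connected surface with non-empty boundary has a section. So the sum of $h$ over $\partial Z_1$ equals its signed sum over the small loops, which is the negative of~\eqref{E:fixed}. Thus $I$ vanishes on boundaries. Applying this to a homotopy shows that $I$ does not depend on the perturbation.
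\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:ends}]
At a zero we have $\nu=0$. So $\sigma$ is a positive measure of mass $k$ that gives no mass to $\partial D$, and $|P_k|<k$.

A sequence of zeros leaving every compact set has a subsequence whose measures converge to a positive measure $\sigma_\infty$ with an atom of mass at least $1$ on $\partial D$. For $\zeta\in\partial D$ consider the harmonic extension of the Fej\'er kernel,
$$K_\zeta(z)=1+2\operatorname{Re}\sum_{j=1}^{k-1}(1-j/k)(z/\zeta)^j .$$
It is non-negative on $D$, equals $k$ at $\zeta$, and vanishes only at the other solutions of $z^k=\zeta^k$. The moment conditions give $\int K_\zeta\,d\sigma_\infty=k$. So every boundary atom has mass at most $1$. If $\zeta$ is an atom of mass $1$, then $\sigma_\infty$ is supported on $\{z^k=\zeta^k\}$. Therefore $\sigma_\infty$ consists of unit masses at the vertices of a regular $k$-gon.

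The principal component of the limit is thus a constant $x\in L$. The lifts $\ell$ stay bounded, and converge to a step function with integral jumps at equally spaced points. The jumps add up to $\gamma$, so the condition $y=0$ gives $x\in\Q^n+\R\gamma$. By~\eqref{E:origin}, $x\notin S$. A unit mass that came from a sphere bubble, or from a point of $\dd$, would force $x\in S$. So all $k$ masses come from Maslov $2$ discs.
\end{proof}

We now describe $X_\varepsilon$ in terms of necklaces with vertices $\zeta_j=\exp(2\pi ij/k)$, $1\le j\le k$. Such a necklace, together with a lift $\ell$, consists of the following:
\begin{itemize}
\item a word $w=(\beta_1,\dots,\beta_k)$ in $\Z^n$ with sum $\gamma$;
\item the value $x\in\R^n/\Z\gamma_0$ of $\ell$ on $(0,1/k)$;
\item discs $v_j\in\M_{\beta_j}$ with $\ev(v_j)=x$ in $L$.
\end{itemize}
The mean of $\ell$ is $x+\sum_j(1-j/k)\beta_j$. So the condition $y=0$ confines $x$ to a circle $C_w$, on which $\varphi$ has degree one. The image $\bar C_w\subset L$ depends only on the cyclic class of $w$. By~\eqref{E:origin}, $N_{w,j}=\M_{\beta_j}\cap\ev^{-1}(\bar C_w)$ is a closed oriented $1$-manifold, of degree $c_1(\beta_j)$ over $\bar C_w$.

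Let $Y$ be the $G$-model given, near its zero set, by
$$\bigsqcup_wC_w\times N_{w,1}\times\dots\times N_{w,k},\qquad(x,v_1,\dots,v_k)\mapsto(\ev(v_j)-x)_j\in\R^k .$$
The group $H_m$ permutes the $k$ factors freely. So each $\Lambda_{m,a}$ is the complexification of a real line. We frame $Y$ by the squares of real unit vectors, and call this the \emph{real framing}.

\begin{lem}\label{L:neck}
For small $\varepsilon$, the $G$-model $(T,(s,P_k-k(1-\varepsilon)))$, restricted to a neighbourhood of the zeros of $X_\varepsilon$, is related to $Y$ by open embeddings, homotopies with compact zero set, and reductions. These preserve the homotopy classes of the discs, of $\varphi$ and of the framing. They preserve orientations up to one overall sign.
\end{lem}

\begin{proof}
\emph{Step 1: expansion of the moments.} Consider $J$-holomorphic discs $u$ converging to a necklace. With $\kappa$ as in (G2), choose $z_j\in\partial D$ and $\lambda_j\to0$ such that $u(z_j\kappa(\lambda_j\,\cdot))$ converges to the $j$-th bubble $v_j$, defined on the upper half-plane. Put $\lambda=\max\lambda_j$.

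Let $A(\varrho)$ be the area of $u$ outside the half-discs of radius $\varrho$ about the $z_j$. Fix a large $R$ and a small $\varrho_0$. For $R\lambda\le\varrho\le\varrho_0$, this part of $u$ lies in a small Darboux ball adapted to $L$. Let $l_j$ be the lengths of the images of the arcs bounding it. An arc of length $l$ in $\C^n$ with ends on $\R^n$ has action at most $l^2/2\pi$. So Stokes' theorem and the Cauchy--Schwarz inequality give
$$A(\varrho)\le\frac43\sum_j\frac{l_j^2}{2\pi}\le-\frac23\,\varrho A'(\varrho).$$
Hence $A(\varrho)=O\big((\lambda/\varrho)^{3/2}\big)$.

Let $\sigma_j$ be the restriction of $u^*\omega$ to the $j$-th half-disc of radius $\varrho_0$, and let $\mathsf a_j$ be its barycentre. Some arc of radius between $\varrho_0/2$ and $\varrho_0$ has $l_j^2=O(\lambda^{3/2})$. Capping it off gives a disc of area exactly $1$, so $\sigma_j$ has mass $1+O(\lambda^{3/2})$. The bound on $A$ also gives
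$$\int|z-z_j|^2d\sigma_j=O(\lambda^{3/2}),\qquad\int_{|z-z_j|>R'\lambda}|z-z_j|\,d\sigma_j=O(\lambda R'^{-1/2})$$
for $R'\ge R$. Let $b(v)$ be the barycentre of $v^*\omega$, a point of the open upper half-plane. Taylor expansion now gives, for $1\le l\le k$,
\begin{equation}\label{E:moments}
P_l=\sum_j\mathsf a_j^l+o(\lambda),\qquad \mathsf a_j=z_j\big(1+i\lambda_jb(v_j)\big)+o(\lambda).
\end{equation}

\emph{Step 2: location of the zeros.} Suppose that $s(u)=0$ and $P_k=k(1-\varepsilon)$, with $\varepsilon\to0$. By Lemma~\ref{L:ends}, Step 1 applies to a subsequence. Power sums are local coordinates on configurations of distinct points, so $\mathsf a_j=(1-\varepsilon)^{1/k}\zeta_j+o(\lambda)$. On the other hand $1-|\mathsf a_j|=\lambda_j\operatorname{Im}b(v_j)+o(\lambda)$.

Taking first the index with $\lambda_j=\lambda$, and then the others, we see that all $\lambda_j$ are comparable to $\varepsilon$, and that $z_j-\zeta_j=O(\varepsilon)$. So we may take $z_j=\zeta_j$ and $\lambda_j=\lambda=\varepsilon/k$, and then $b(v_j)=i$.

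Use the notation of (G2). Let $K\subset T_\infty$ be a compact invariant neighbourhood of the compact set $\{\nu=0,\ y=0,\ b(v_j)=i\text{ for all }j\}$. We have shown that, for small $\varepsilon$, all the zeros in question lie in the interior of $g_\lambda(K)$.

\emph{Step 3: the homotopy.} At the points of $K$ where $\nu\circ g_\lambda=0$, formula~\eqref{E:moments} shows that $\lambda^{-1}(P_1,\dots,P_{k-1},P_k-k(1-\varepsilon))\circ g_\lambda$ is uniformly close to
$$\Big(il\sum_j\zeta_j^l\,(b(v_j)-i)\Big)_{l=1,\dots,k}.$$
This is an invertible $G$-equivariant linear function of $(b(v_j)-i)_j$. First replace the rescaled moments by this function. Then replace $\nu\circ g_\lambda$, $y\circ g_\lambda$ and $\varphi\circ g_\lambda$ by their limits $\nu$, $y$ and $\varphi$. For small $\varepsilon$, neither linear homotopy has zeros on $\partial K$.

We arrive at the section $(\nu,y,b(v_j)-i)$ on $T_\infty$. It is a reduction of the section
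$$\big(\nu,\ y,\ b(v_j)-i,\ v_j(\infty)-u_0(\zeta_j)\big)$$
on $T_0\times\mathcal B^k$. Reduce the latter instead by its first three groups of components. Since $\{b=i\}\subset\mathcal B$ is $\M$, we obtain the manifolds $C_w\times\prod_j\M_{\beta_j}$ with the section $(\ev(v_j)-x)_j$. A last reduction, by the components normal to $\bar C_w$, gives $Y$.

\emph{Step 4: the framing.} On a constant disc, $D_\alpha$ is invertible for every $\alpha\in(0,1)$, as one sees from Fourier series. The same holds on $T_0$ near $\nu=0$, for $\alpha\in[1/m,1-1/m]$. By (G3), the line $\det D_\alpha$ of the glued disc is therefore the complexification of a real line that does not depend on $\alpha$. This identification respects the real structure at $\alpha=1/2$. At $\alpha=a/m$ it agrees, up to homotopy, with the one given by the reductions above. The line $\det E_\alpha$ is constant on $K$. So $\tau$ is homotopic to the real framing.
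\end{proof}

Lemmas~\ref{L:ends} and~\ref{L:neck}, apart from the statement about the framing, did not use $e\mid k$. They hold for the unmodified section with any $k\ge1$ and any positive multiple $\gamma$ of $\gamma_0$. We will need this in the proof of Lemma~\ref{L:clean}.

\begin{proof}[Proof of Theorem~\ref{T:value}]
Near its zeros, $X_\varepsilon$ is induced from the $G$-manifold $\{P_k>0\}$. The model on that manifold is, up to rescaling, the reduction by $\operatorname{Im}P_k$ of the model in Lemma~\ref{L:neck}. So $I(X_\varepsilon)=\pm I(Y)$.

Over $\bar C_w$, the manifold $N_{w,j}$ is bordant to $|c_1(\beta_j)|$ copies of $\bar C_w$, each with the sign of $c_1(\beta_j)$. Choose a bordism depending only on $\beta_j$ and the cyclic class of $w$. Attach cylindrical ends to get a proper map $\phi_j\colon Q_j\to\bar C_w\times\R$. The manifolds $C_w\times[0,1]\times\prod_jQ_j$, with the section $(\phi_j-(x,t))_j$ and the real framing, form a two-dimensional $G$-model. By Lemma~\ref{L:model} we may therefore assume that each $N_{w,j}$ is such a union of copies. Call the copies \emph{letters}.

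The section of $Y$ is now transverse. Its zero set has one circle for each word of $k$ letters with total boundary class $\gamma$, and the sign of this circle is the product of the signs of the letters. The signed number of circles is $c_k(\gamma)$.

A circle has non-trivial isotropy exactly when its word is fixed by $H_p$. Since $p$ is odd, the signed number of these circles is $c_{k/p}(\gamma/p)$. On them the $\delta_{m,a}$ are real and non-zero, so $\Theta_{m,a}>0$ and they contribute nothing.

Consider any other word, and let $N$ be the order of its stabilizer in $G$. Then $p\nmid N$, and the stabilizer acts freely on the circle. So the circle is an $N$-fold multisection over its image $C$ in the quotient. As $\varphi$ has degree $\pm1$ on it, $Nh(C)=\pm1$ in $\Z/e$. The orbit contains $k/N$ words, so each word contributes its sign divided by $k$. This proves the first assertion.

In the vertex case we choose the bordisms more carefully. If $w$ is not the constant word $(\beta,\dots,\beta)$, then some $\beta_j$ lies outside $\Delta$. The map $N_{w,j}\to\bar C_w$ lifts to the covering space with fibres $\pi_2(M,L,x)$, and the lift has degree zero over every component. So it bounds over this covering space. Use this null-bordism for all factors of type $\beta_j$, and cylinders for the others. The class $A$ is defined on the resulting two-dimensional model, so $w$ contributes nothing to any $I(X_\varepsilon^A)$.

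If $w$ is constant, then $G$ acts trivially on $C_w$. Pulling $N_{w,j}$ back to $C_w$ does not change the model near its zeros. The pullback splits according to the class $B$, into pieces of degree $n_B$. Treat each piece separately, and count words as before.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:clean}]
There are no zeros with $\deg\dd\ge k$, because at a zero $u$ is holomorphic and non-constant. Stratify the other bad discs by their isotropy group $H_m$ and the multiplicities of $\dd$. Put $d=k/m$ and write $u(z)=v(z^m)$. If $m>1$, the multiplicity of $0$ in $\dd$ is a multiple $mo_0$ of $m$. If $m=1$, put $o_0=0$ and treat $0$ like any other point. Let $o_1,\dots,o_j$ be the multiplicities of the other $H_m$-orbits in $\dd$.

In a limit, $\deg\dd$ can increase, points can merge or reach the centre, and the isotropy can grow. So we can order the finitely many strata in such a way that each initial segment, together with $\{\deg\dd\ge k\}$, is closed. We remove the zeros one stratum at a time.

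At each step the zeros in the current stratum form a compact set, by Lemma~\ref{L:ends} and the previous steps. We enlarge $V$ so that at these zeros the equation for $v$ is regular, with submersive evaluation at the $j$ points. A compactly supported equivariant change of $s$ on the stratum extends to $\U$, by Tietze's theorem and averaging. We take the extension to have compact support and to vanish on the earlier strata. When $V$ is enlarged, earlier changes are extended in the same way, with values in the old space $E$. This does not alter the zero set.

The $H_m$-invariant solutions, together with the positions of the points, depend on
$$\dim V^{H_m}+n+2(d-o_0-\dots-o_j)+2j$$
parameters. On them $s$ takes values in $E^{H_m}$, which has dimension $\dim V^{H_m}+n-1+2(d-1)$. Suppose that $\iota$ of the orbits are required to map into $S$. Then the expected dimension of the zero set modulo $S^1$ is
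\begin{equation}\label{E:dim}
2-2o_0-2\sum_{i\ge1}(o_i-1)-2\iota .
\end{equation}
Each of the $j$ orbits lowers this number by at least $2$. An orbit of multiplicity at least $3$, or of multiplicity $2$ and mapped into $S$, lowers it by at least $4$. So~\eqref{E:dim} is negative on all bad strata except those with $o_0=1$ and $j=0$. Where it is negative, a small perturbation removes the zeros, since $S^1/H_m$ acts freely on the stratum.

It remains to treat the stratum $\mathcal V$ on which $m>1$ and $\dd=m[0]$. Here $v$ has area $l=d-1\ge1$ and boundary class $\gamma/m$.

Assume (b). If no disc has area $k$ and boundary class $\gamma$, then $T$ is empty and both sides of the congruence in Theorem~\ref{T:cong} vanish; we exclude this trivial case. Otherwise a point of $\mathcal V$ would give a sphere class with $c_1=m$, which contradicts (b) because $m\mid e$. So $\mathcal V$ is empty.

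Assume (a). Perturb $s$ so that its zeros in $\mathcal V/S^1$ are non-degenerate. We claim that their signed number is zero in each component of the space of smooth pairs $(v,\ell)$.

The moments satisfy $P_{mi}(u)=mP_i(v)$, and $y(u)=y(v)$. So we are counting solutions of a compactly supported modification of the system
$$\nu=0,\quad y=0,\quad\varphi=0,\quad P_1(v)=\dots=P_l(v)=0 .$$
Undo the modification by a linear homotopy, and then deform the last equation to $P_l(v)=l(1-\varepsilon)$. We regard this as a homotopy on ideal discs of area $l$, with no incidence condition at the centre. By Lemma~\ref{L:ends}, applied with $l$ in place of $k$, its zero set is compact. At its two ends there are no zeros with non-zero divisor.

By the count leading to~\eqref{E:dim}, the strata with non-zero divisor have codimension at least $2$. So the induction above, now without any group action, removes them from the one-dimensional zero set of the homotopy. Hence the signed count in each component is unchanged.

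By Lemma~\ref{L:neck}, the final count in a component is a sum of products $\pm n_{B_1}\cdots n_{B_l}$ with $\sum\partial B_i=\gamma/m$. By (a) there is a linear function $\eta$ with $\eta\le1$ on $\Delta$ and $\eta(\gamma)=k$. Since $\eta(\gamma/m)=d>l$, some $\partial B_i$ lies outside $\Delta$. So every product vanishes, which proves the claim.

Pair off zeros of opposite signs that lie in the same component, and join each pair by a path $v_t$ of smooth maps. Choose smooth inhomogeneous terms $\nu_t$, with the given values at the endpoints, such that $\bar\partial_Jv_t=\nu_t(z,v_t)$. Enlarge $V$ so that it covers the cokernels along these paths. Next approximate $\nu_t$, in $L^4$ over $D$ and $C^2$ over $M$, by terms supported in $\operatorname{int}D\setminus0$ that lie in a finite-dimensional rotation-invariant space. Add their pullbacks under $z\mapsto z^m$ to $V$. By the implicit function theorem, each path deforms with fixed endpoints into the regular part of $\mathcal V$.

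The regular part of $\mathcal V/S^1$ is an oriented manifold, and $s$ is a section of an oriented bundle over it whose rank equals its dimension. The signed number of zeros is now zero on every component. So a compactly supported change removes all of them.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:zero}]
Consider a point of $T^{H_m}$ with bubbles, where $m>1$. By Lemma~\ref{L:clean}, $H_m$ permutes the bubbles freely. Over the $H_m$-fixed part of a gluing chart, $\Lambda_{m,a}$ is therefore a tensor product of two lines. The first is formed from $D_{a/m}$ on the principal component and from $E_{a/m}$. The second is the complexification of a real line, which accounts for one bubble from each orbit, with its position and gluing parameter.

Away from the nodal curves, (G3) gives a decomposition of the same form for every $\Lambda_\alpha$. At $\alpha=a/m$ the two decompositions agree up to homotopy and a real isomorphism of the second factors, which does not affect their squares. So $\tau_{m,a}$ is homotopic there to the product of two trivializations: the one transported from $\alpha=1/2$ in the first factor, and the real one in the second. This product extends over the whole chart. Thus $\tau_{m,a}$ does not wind around the nodal locus, which has codimension $2$. An invariant partition of unity, applied to local logarithms, now deforms it to a framing defined everywhere.

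Finally, consider $T\times[\varepsilon,2]$ with the section $(s,\rho-1+t)$. Its zero set is identified with $\{s=0,\ \rho\le1-\varepsilon\}$, which is compact by Lemma~\ref{L:ends}. So it is a two-dimensional model. It restricts to $X_\varepsilon$ at $t=\varepsilon$, and has no zeros at $t=2$. Lemma~\ref{L:model} gives $I(X_\varepsilon)=0$. The same argument applies to any union of components of $T$.
\end{proof}

\section{Basic notions and standard facts on holomorphic discs}\label{S:basic}

\subsection{Tameness, monotonicity and disc counts}

A symplectic manifold is tame if it has a compatible almost complex structure whose metric is complete and geometrically bounded. We only use such structures. The torus $L$ is monotone if area is a positive multiple of the Maslov index on $\pi_2(M,L)$. With our scaling all discs have integer area, and the area of a sphere is its Chern number. The kernel $\pi_2(M)$ of $\partial\colon\pi_2(M,L)\to\pi_1(L)$ is central, and $\partial B$ acts on $\pi_2(M,L)$ as conjugation by $B$.

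For generic $J$ the following facts hold~\cite{BC,FOOO,La,MS}. Maslov $2$ discs are simple and regular, and $\M$ is a closed oriented $n$-manifold. The map $\ev$ lifts to the covering space of $L$ with fibres $\pi_2(M,L,x)$, and $n_B$ is the degree of the lift over the point $B$. It does not depend on $J$. Simple spheres are regular. Spheres of area $1$ with a marked point form a manifold of dimension $2n-2$, whose evaluation map is proper and transverse to $L$. In particular $S$ is closed.

\subsection{Inhomogeneous terms}

Solutions of $\bar\partial_Ju=\nu(z,u)$ are pseudo-holomorphic sections of $D\times M$, for an almost complex structure depending on $\nu$~\cite[Chapter 8]{MS}. So Gromov compactness holds when $\nu$ stays in a bounded subset of $V$.

We call $(u,\nu)$ regular if the linearization in both variables is onto. By unique continuation, inhomogeneous terms supported over any given open subset of $D$ span the cokernel of $D_u$. This remains true for $D_u$ restricted to sections that vanish at finitely many points. Terms with a finite Fourier expansion under rotation are dense. So a compact family of solutions becomes regular, with submersive evaluation at given points, after $V$ is enlarged. A stable map is regular if its components are regular and the matching conditions at its nodes are transverse. This is an open condition.

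\subsection{Gluing}

We use gluing only at regular stable maps without automorphisms, in the following standard forms. See~\cite[Chapter 10]{MS}, \cite[Section 4]{BC} and~\cite[Chapters 7 and 8]{FOOO}, and see~\cite{FOOO2} for smoothness at nodal curves. All constructions are equivariant under a finite group if the auxiliary choices are invariant.

\smallskip\noindent\textbf{(G1)} Regular stable maps with sphere bubbles form, together with the nearby smooth solutions, a smooth oriented manifold. Its charts are given by the nodal stratum and one complex gluing parameter for each node. To get a smooth $S^1$-action on $T$, we apply this to the slice $\varphi=0$ with its $H_e$-action, and then induce.

\smallskip\noindent\textbf{(G2)} Let $\kappa(z)=(2+iz)/(2-iz)$. Let $\mathcal B$ be the space of Maslov $2$ discs parametrized by the upper half-plane. Let $T_0$ be the space of solutions $(u_0,\nu)$ near the constant discs. Suppose that
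$$T_\infty=\{(u_0,\nu,v_1,\dots,v_k)\in T_0\times\mathcal B^k:\ v_j(\infty)=u_0(\zeta_j)\}$$
is cut out transversally; lifts $\ell$ are carried along in the obvious way. For compact $G$-invariant $K\subset T_\infty$ and small $\lambda>0$, there is a smooth $G$-equivariant open embedding $g_\lambda$ of a neighbourhood of $K$ into the space of smooth solutions.

As $\lambda\to0$, the glued disc $u$ Gromov converges to the given configuration, and $u(\zeta_j\kappa(\lambda\,\cdot))\to v_j$, uniformly on $K$. Conversely, solutions converging in this way to an interior point of $K$ eventually lie in $g_\lambda(K)$. The map $g_\lambda$ respects the orientations given by the spin structure, up to one overall sign.

\smallskip\noindent\textbf{(G3)} Linear gluing identifies the index of a glued operator with the sum of the indices of its pieces, minus the spaces $T_xL$ or $T_xM$ at the nodes. It is continuous in compact families of operators. On the kernels of the surjective stabilized operators it is homotopic, through equivariant isomorphisms, to the differential of the gluing map.

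This construction modifies sections only near the necks and the bubbles. Suppose that $H_m$ permutes the bubbles freely. Then a section twisted by $\alpha$, as in Section~\ref{S:framing}, is freely prescribed on one bubble from each orbit, and the twist plays no role there. So the construction applies to $D_\alpha$, continuously in $\alpha\in[1/m,1-1/m]$ and compatibly with complex conjugation. It identifies $\det D_\alpha$ for the glued disc with $\det D_\alpha$ for the principal component, tensored with the complexification of a real line that does not depend on $\alpha$.

\end{document}
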